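\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\title[The Burnside problem for torus homeomorphisms]{Braids, axes and the Burnside problem for torus homeomorphisms}
\author{Claude}
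\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We show that a group of torus homeomorphisms isotopic to the identity in which every element has finite order is abelian, and that the same holds for germs of orientation-preserving homeomorphisms of the plane. No invariant measure, regularity or bound on the orders is assumed. The main tool is the braid traced by an orbit of the group, whose axis we use to order the group.

This settles the Burnside problem for homeomorphisms of every surface of finite type other than the sphere and the projective plane.
\end{abstract}

\maketitle

\footnotesize
\tableofcontents
\normalsize

\section{Introduction}

\subsection{Torsion and algebra}
Let $\Homeo_0(T^2)$ be the identity component of the homeomorphism group of the torus. We study its \emph{periodic} subgroups, those in which every element has finite order. The \emph{Burnside problem} for a group asks whether its finitely generated periodic subgroups are finite. The answer is positive for linear groups and for homeomorphisms of the circle; the question for surfaces goes back to Farb and Ghys (see \cite{Fisher}). Our first result answers it on the torus, the second is a local counterpart, and the third collects the consequences for other surfaces.

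\begin{maintheorem}\label{thm:torus}
Every periodic subgroup of $\Homeo_0(T^2)$ is abelian.
\end{maintheorem}

\begin{maintheorem}\label{thm:germs}
Every periodic group of germs of orientation-preserving homeomorphisms of $(\RR^2,0)$ is abelian.
\end{maintheorem}

\begin{maintheorem}\label{thm:surfaces}
Let $S$ be a connected surface of finite type, and let $G$ be a finitely generated periodic subgroup of $\Homeo(S)$. Then $G$ is finite, unless possibly $S$ is the sphere or the projective plane and $G$ has no finite orbit.
\end{maintheorem}

For compact surfaces of negative Euler characteristic this is not new, see Guelman--Liousse \cite{GL2} and the recent note \cite{Seo}. There the identity component has no torsion at all. On the torus, Guelman and Liousse \cite{GL1} proved finiteness for groups which preserve a probability measure, and for $2$-groups. On the sphere they treated groups of $C^1$ diffeomorphisms with a finite orbit \cite{GL2}, where the derivative at a fixed point is available. Hurtado, Kocsard and Rodr\'iguez Hertz \cite{HKR} treated smooth area-preserving groups of finite exponent. An infinite finitely generated periodic group might well be non-amenable, so that an invariant measure cannot be taken for granted. We do not settle the case of the sphere without a finite orbit.

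Throughout we use Ker\'ekj\'art\'o's theorem: an orientation-preserving periodic homeomorphism of the disc or the sphere is conjugate to a rotation, and so is an orientation-preserving periodic germ \cite{CK}.

\begin{proof}[Theorem~\ref{thm:surfaces} from Theorems~\ref{thm:torus} and~\ref{thm:germs}]
We may pass to the orientation cover and to subgroups of finite index, so assume that $G$ preserves an orientation. Suppose that $S$ has punctures or boundary, or that $G$ has a finite orbit. Fill in the punctures and collapse the boundary circles to points. A subgroup of finite index now fixes a point. It acts faithfully on the germ at this point, so it is abelian, hence finite. In the remaining case $S$ is closed of positive genus. Its mapping class group is virtually torsion-free, so we may assume $G\subset\Homeo_0(S)$. This group is torsion-free in genus at least two, and Theorem~\ref{thm:torus} applies in genus one.
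\end{proof}

Conejeros \cite{Con} proved the following statement for finitely generated groups which are $2$-groups or preserve area.

\begin{corollary}
A group of orientation-preserving homeomorphisms of the sphere which has finite exponent and contains an involution is finite.
\end{corollary}
\begin{proof}
The centralizer of the involution preserves its two fixed points. By Theorem~\ref{thm:germs} it has a subgroup of index at most two which is locally cyclic, so it is finite. A periodic group containing an involution with finite centralizer is locally finite, by Shunkov's theorem \cite{Shu}. The finite subgroups are isomorphic to subgroups of $\mathrm{SO}(3)$ of bounded exponent, so their orders are bounded.
\end{proof}

\subsection{Free actions and orders}
On the circle, a group which acts freely is abelian because its lift to the line is ordered. We will find such an order in dimension two.

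Let $\An=\RR/\ZZ\times\RR$, with universal cover $\RR^2$ and deck transformation $T(\xi_1,\xi_2)=(\xi_1+1,\xi_2)$. A \emph{germ} will be the germ at the upper end of a homeomorphism of $\An$ which preserves the orientation and the ends. By the Schoenflies theorem these are the germs of Theorem~\ref{thm:germs}. A group $H$ of germs \emph{acts freely} if each non-trivial element has no fixed point near the end. The germs of lifts to $\RR^2$ form a central extension $\hH$ of $H$ by $\langle T\rangle$. Everything follows from the next alternative.

\begin{maintheorem}\label{thm:alternative}
Let $H$ be a countable group of germs which acts freely. Then at least one of the following holds.
\begin{enumerate}
\item $\hH$ has a left-invariant total preorder for which $1<T$.
\item $\hH$ has a normal subgroup $N$ with $N\cap\langle T\rangle=\{1\}$, which contains $[g,h]$ whenever some positive power of $g$ lies in $\langle T\rangle$.
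\end{enumerate}
\end{maintheorem}

\begin{lemma}\label{lem:algebra}
Let $\Gamma$ be a group with a left-invariant total preorder, in which every element has a central positive power. Then $K=\{g: 1\leq g\leq 1\}$ is a normal subgroup which contains all commutators, and $\Gamma/K$ is torsion-free.
\end{lemma}
\begin{proof}
For $n>0$ the elements $g$ and $g^n$ compare with $1$ in the same way. Taking $g^n$ central, we see that the semigroup $\{g\geq 1\}$ is invariant under conjugacy. So $K$ is normal and $\Gamma/K$ is bi-ordered. Roots are unique in a bi-ordered group, hence $(hgh^{-1})^n=g^n$ implies $hgh^{-1}=g$ in $\Gamma/K$.
\end{proof}

\begin{proof}[Theorem~\ref{thm:germs} from Theorem~\ref{thm:alternative}]
We may assume that the group $H$ has two generators. Each element is conjugate to a rotation. So $H$ acts freely, $\hH$ is torsion-free, and each element of $\hH$ has a positive power in $\langle T\rangle$. In both cases of Theorem~\ref{thm:alternative} we get a subgroup, $K$ or $N$, which contains all commutators and meets $\langle T\rangle$ trivially. It consists of torsion elements, so it is trivial.
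\end{proof}

\begin{proof}[Theorem~\ref{thm:torus} from Theorems~\ref{thm:germs} and~\ref{thm:alternative}]
Let $G\subset \Homeo_0(T^2)$ be periodic with two generators, and let $\widetilde G$ be the group of lifts of its elements to $\RR^2$. A non-trivial element of $G$ has no fixed point, since its Lefschetz number is zero and a fixed point would have index one. Thus $\widetilde G$ acts freely and is torsion-free, and each of its elements has a positive power in the central subgroup $\ZZ^2$. For each primitive $v\in\ZZ^2$ the group $H_v=\widetilde G/\ZZ v$ acts freely on the annulus $\RR^2/\ZZ v$. We apply Theorem~\ref{thm:alternative} to $H_v$, with $\hH_v=\widetilde G$ and $T=v$, to show that $\widetilde G$ is solvable.

Suppose that (1) holds for some $v$, and let $K$ be as in Lemma~\ref{lem:algebra}. Since $K\cap\ZZ v$ is trivial, $K\cap \ZZ^2\subset\ZZ v'$ for some primitive $v'$. The image of $K$ in $H_{v'}$ is then periodic, hence abelian. So $\widetilde G$ is solvable.

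Suppose that (2) holds for every $v$, with subgroup $N_v$. Each commutator $k$ lies in some $N_v$. Assume $k\neq1$, and choose $v'$ primitive so that $k$ has a positive power in $\ZZ v'$. As $N_v\cap\ZZ^2$ has rank one, every element of $N_v$ has a positive power in $\ZZ v'$. For any $h$, the commutator $[k,h]$ lies in $N_v\cap N_{v'}$. It therefore has a positive power in $N_{v'}\cap\ZZ v'$, and is trivial. So $\widetilde G$ is nilpotent.

A finitely generated solvable periodic group is finite, so the center of $\widetilde G$ has finite index. By Schur's theorem the commutator subgroup of $\widetilde G$ is finite, hence trivial.
\end{proof}

\subsection{Ingredients for the alternative}
Hensel and Le Roux \cite{HLR} obtain a Tits alternative for subgroups of $\Homeo_0(T^2)$ which contain an element whose rotation set has interior. Such an element acts loxodromically on the fine curve graph \cite{BHMMW}, and their metric WPD property controls the homeomorphisms which preserve its axis. A periodic group contains no loxodromic element. Our starting point is that it may nevertheless \emph{commute} with a loxodromic object.

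Move a point once around the annulus. Since the action is free, every finite part of its orbit traces a braid. These braids are compatible with forgetting strands, and we treat them as a single object $M$. The group $\hH$ acts on the corresponding family of marked annuli, with $T$ acting as $M$. If all the braids are supported in discs, we get case (2). Otherwise one of them is pseudo-Anosov, and we use the axis of $M$ to produce an order.

There are two difficulties. No finite set of strands is invariant under the group, and the complexity of $M$ may blow up as strands are added. Moreover an axis usually gives only a quasimorphism, while we need an exact order. Three ingredients deal with this.

The first is a one-sided bound which does not depend on the number of strands. The complement of the graphs of finitely many elements of $H$ fibers over both factors of $\An\times\An$. Through the Thurston norm, this yields arcs which $M$ moves essentially in one direction (Proposition~\ref{prop:monotone}). The second is a metric on arcs, hyperbolic with a uniform constant, in which these arcs lie on the axis (Proposition~\ref{prop:axis}). If the speed of $M$ along the axis is unbounded, this already gives the order. If the speed is bounded, we get a finiteness statement modeled on metric WPD. The third ingredient then reads off the order at a typical boundary point of a coarse rotation set (Section~\ref{sec:bounded}).

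Several ideas come from elsewhere. Braids traced by orbits are a classical tool, see \cite{GG}, and Calegari \cite{Cal} uses them to order groups acting on the plane. Working with larger and larger finite sets of marked points and uniform hyperbolicity constants is the method of Bowden, Hensel and Webb \cite{BHW}. Our chains of arcs are a version of the quasi-paths of \cite[Section~7]{HLR}, and our two forcing lemmas are elementary relatives of the forcing theory of Le Calvez and Tal \cite{LCT}.

\subsection{Organization of the paper}
Section~\ref{sec:braid} constructs $M$ and treats case (2). Section~\ref{sec:monotone} proves the one-sided bound. The hyperbolic metric is introduced in Section~\ref{sec:fingers}. Sections~\ref{sec:axes} and~\ref{sec:bounded} construct the order, for unbounded and bounded speed respectively. Section~\ref{sec:examples} contains examples and a question. In Sections~\ref{sec:braid} to~\ref{sec:bounded}, $H$ is a countable group of germs which acts freely.

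\section{The braid of an orbit}\label{sec:braid}

\subsection{Marked annuli}
A \emph{level} is a non-empty finite subset $F\subset H$. Let $\widehat F\subset\hH$ be its preimage. For $\xi$ in a sufficiently high upper half-plane, the points $q\xi$, $q\in\widehat F$, are pairwise distinct. They project to $|F|$ points of $\An$, and we write $S_F(\xi)$ for the annulus with these marked points. When $\xi$ moves along a path, the motion of the marked points extends to an isotopy of $\An$. Half-planes are simply connected, so this identifies all the $S_F(\xi)$, canonically up to isotopy relative to the marked points. We get a single marked annulus $S_F$. In its universal cover $\widetilde S_F$ the marked points are labeled by $\widehat F$. For $F\subset F'$, we obtain $S_F$ from $S_{F'}$ by forgetting marked points.

A representative of $g\in\hH$ sends $q\xi$ to $(gq)\xi=(gqg^{-1})(g\xi)$. It can thus be read as a map $S_F(\xi)\to S_{gF}(\xi)$, or as a map $S_F(\xi)\to S_{gFg^{-1}}(g\xi)$. This defines isotopy classes
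\[
\lambda_g\colon S_F\to S_{gF},\qquad \phi_g\colon S_F\to S_{gFg^{-1}},
\]
with lifts which act on labels by $q\mapsto gq$ and $q\mapsto gqg^{-1}$. They do not depend on the representative: two representatives agree on a neighborhood of the end which, for $\xi$ high enough, contains all the marked points, and the Alexander trick applies to its complement. These classes are compatible with forgetting, and $\phi_{gh}=\phi_g\phi_h$.

\begin{definition}
We set $M=\phi_T$. This is a mapping class of each $S_F$, with a lift to $\widetilde S_F$, also denoted $M$, which fixes every marked point.
\end{definition}

Concretely, $M^{-1}$ is the braid traced by the marked points when $\xi$ moves to $T\xi$. It commutes with all $\lambda_g$ and $\phi_g$.

\subsection{Reduction}
We view $S_F$ as a punctured sphere and use the Nielsen--Thurston classification \cite[Chapter~13]{FM}. Since $M$ fixes every puncture, it preserves each curve of its canonical reduction system and each complementary piece. A periodic orientation-preserving mapping class of the sphere with three fixed punctures is trivial. So on each piece $M$ is either the identity or pseudo-Anosov.

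The maximal discs of $\An$ bounded by reduction curves will be called \emph{reduction discs}. The pieces which are not contained in them are \emph{annular}. Each annular piece contains a marked point or is adjacent to a reduction disc.

\begin{lemma}\label{lem:pieces}
Let $F$ be a level.
\begin{enumerate}
\item If $M$ is pseudo-Anosov on an annular piece, then collapsing the boundary circles of this piece gives $M$ on $S_{F'}$ for some $F'\subset F$.
\item If there is no such piece, $M$ is supported in the reduction discs.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), keep the marked points of the piece and one marked point in each adjacent reduction disc. In case (2), the lift $M$ agrees with a power of $T$ over each annular piece. This power is trivial because $M$ fixes all marked points. Hence there is no twisting between two annular pieces.
\end{proof}

\begin{proposition}[Braids supported in discs]\label{prop:discs}
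If there is no level on which $M$ is pseudo-Anosov, then case (2) of Theorem~\ref{thm:alternative} holds.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:pieces}, $M$ is supported in its reduction discs at every level. For $q,q'\in\hH$, write $q\sim q'$ if $q=q'$, or if at some level these two marked points lie in the same lift of a reduction disc.

Let $F\subset F'$. On $S_F$, the class $M$ is supported in the reduction discs of level $F'$. Its canonical reduction curves can therefore be isotoped into these discs, and so can the reduction discs of level $F$. Consequently a relation $q\sim q'$ persists at all larger levels, and $\sim$ is an equivalence relation. Using $\lambda_g$ and $\phi_g$, we see that it is invariant under left multiplication and conjugacy. So the class $N$ of $1$ is a normal subgroup. A lifted disc contains at most one lift of each marked point, whence $N\cap\langle T\rangle=\{1\}$.

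Suppose $g^n=T^m$ with $n>0$, and let $h\in\hH$. Let $F$ be the image in $H$ of the finite set $\{1\}\cup\{g^ihg^{-i}:i\in\ZZ\}$. Then $\phi_g$ is a mapping class of $S_F$ which commutes with $M$, and $\phi_g^n=M^m$. It permutes the reduction discs, and it becomes periodic once they are collapsed to marked points. It then fixes the two ends and the point labeled $1$, so it is trivial. Its lift fixes the label $1$, hence preserves every lifted disc and every marked point outside the discs. This shows that $ghg^{-1}\sim h$, that is, $[g,h]\in N$.
\end{proof}

From now on we fix a level $F_0$ on which $M$ is pseudo-Anosov, and we aim at case (1). After applying some $\lambda_g$ we may assume $1\in F_0$.

\section{Monotone arcs}\label{sec:monotone}
In this section we show that $M$ cannot move points to the right quickly, however large the level is.

\subsection{The second fibration}
We use the following classical results on the Thurston norm $\|\cdot\|$. For the version of Fried's theorem with boundary, see also \cite[Appendix]{Landry}.

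\begin{theorem*}[Stallings \cite{Sta}, Thurston \cite{Thu}, Fried \cite{Fried}]
Let $V$ be the mapping torus of a pseudo-Anosov homeomorphism of a compact oriented surface with boundary, and let $\alpha\in H^1(V;\ZZ)$ be the class of the fibration.
\begin{enumerate}
\item A surjection $\beta\colon\pi_1V\to\ZZ$ with finitely generated kernel is the class of a fibration whose fiber has fundamental group $\ker\beta$.
\item The class $\alpha$ is interior to the cone over a top-dimensional face of the unit ball of $\|\cdot\|$. Every class in the closed cone is non-negative on the asymptotic cycles of the suspension flow.
\end{enumerate}
\end{theorem*}

\begin{lemma}[One-sided bound]\label{lem:onesided}
Suppose that $M$ is pseudo-Anosov on $S_F$, and blow up the punctures of its pseudo-Anosov representative to circles. Then every invariant probability measure has rotation number at most $1$ around the annulus, for the lift $M$.
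\end{lemma}
\begin{proof}
Let $U_t=\RR/\ZZ\times(t,\infty)$, and for large $s,t$ put
\[
E(s,t)=\{(\xi,\eta)\in U_s\times U_t:\ \eta\notin F\xi\}.
\]
Write $\alpha,\beta\in H^1(E(s,t);\ZZ)$ for the winding numbers of $\xi$ and $\eta$. If $s\gg t$, the projection to $\xi$ is a fiber bundle, and $E(s,t)$ is homotopy equivalent to the mapping torus $V$ of $M^{-1}$. If $t\gg s$, the projection to $\eta$ is a fiber bundle whose fiber is the annulus $U_s$ with the $|F|$ points of $F^{-1}\eta$ removed. For $t_1\ll t_2\ll\dots\ll t_5$ we have inclusions
\[
E(t_5,t_4)\subset E(t_3,t_4)\subset E(t_3,t_2)\subset E(t_1,t_2).
\]
The composition of any two consecutive ones is a map of bundles which is a homotopy equivalence on base and fiber. So the middle inclusion induces an isomorphism on fundamental groups. It follows that $\beta\colon\pi_1V\to\ZZ$ is onto, with kernel free of rank $|F|+1$. By Stallings' theorem $\|\beta\|\leq|F|$. Also $\|\alpha\|\leq |F|$.

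We claim that $\|\alpha+\beta\|\geq2|F|$. Filling the $|F|$ strands back into $V$ gives $T^2\times[0,1]$. The class $\alpha+\beta$ vanishes on the meridians and takes the value $2$ on each strand. So a dual surface can be capped off with meridian discs, and it then has algebraic intersection number $2$ with each strand. Spheres and properly embedded discs in $T^2\times[0,1]$ have intersection number zero with the strands. The other components have non-positive Euler characteristic, and together they meet the strands at least $2|F|$ times. This proves the claim.

The norm is therefore linear on the segment from $\alpha$ to $\beta$, and $\beta$ lies in the closed cone of $\alpha$. A measure with rotation number $r$ for $M$ gives an asymptotic cycle on which $\alpha=1$ and $\beta=1-r$. Hence $r\leq1$.
\end{proof}

\subsection{Lines and arcs}
An \emph{arc} of level $F$ is an isotopy class of simple arcs in $S_F$ which join the two ends and avoid the marked points. We denote the set of arcs by $\cA_F$. Similarly, a \emph{line} is an isotopy class of simple arcs in $\widetilde S_F$ which join the two boundary lines of the compactified strip, with endpoints free to slide. Fix a complete hyperbolic metric of finite area on the complement of the marked points of $S_F$. Unless we say otherwise, arcs and lines are represented by geodesics.

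For lines $a,b$, write $a\leq b$ if $a=b$ or $a$ lies to the left of $b$. This holds for the geodesics as soon as it holds for some representatives. Any two lines have a least upper bound $a\vee b$, the class of the right-hand boundary of $a\cup b$. The maps $T$ and $M$ preserve the order, hence commute with $\vee$. A line $a$ is a lift of an arc if and only if $a\leq Ta$.

\begin{definition}
An arc is \emph{monotone} if its lifts $a$ satisfy $Ma\leq T^2a$.
\end{definition}

This property is preserved by forgetting marked points, and by the maps $\phi_g$.

\begin{proposition}\label{prop:monotone}
There is a monotone arc at every level.
\end{proposition}
\begin{proof}
Take a Nielsen--Thurston representative of $M$ on the compactified annulus. We thicken each reduction curve to an annulus in whose interior all orbits travel from one boundary circle to the other. Every ergodic measure is then carried by a reduction disc or by an annular piece. The rotation number is zero on the reduction discs and on the pieces where $M$ is the identity, since $M$ fixes the marked points. On the other annular pieces it is at most $1$, by Lemmas~\ref{lem:pieces} and~\ref{lem:onesided}. So the horizontal displacement of the $n$-th iterate is at most $n+o(n)$, uniformly.

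Let $b$ be a lift of any arc, and put $\psi=T^{-2}M$. For large $n$ we have $\psi^nb\leq b$. The line $a=b\vee\psi b\vee\dots\vee\psi^{n-1}b$ satisfies $a\leq Ta$ and $\psi a\leq a$.
\end{proof}

\section{Fingers}\label{sec:fingers}
In this section we equip $\cA_F$ with a hyperbolic metric. From now on all levels contain $1$, and $o$ denotes the corresponding marked point. The symbol $O(1)$ stands for a quantity bounded by a universal constant.

\subsection{A planar tree}
Make $\An$ into a hyperbolic orbifold with two cusps and a cone point of order two at $o$. Let $\HH$ be its universal cover and $\Delta$ the deck group. The lifts of the simple geodesic joining the two cusps tile $\HH$ by ideal squares. The dual tree $\cT$ is planar and $4$-valent, and $\Delta$ acts transitively on its vertices and on its edges. We orient the edges in the direction of $T$. Around each vertex, incoming and outgoing edges alternate.

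A homeomorphism of $\An$ which preserves the orientation, the ends and $o$ is isotopic to the identity relative to $o$. It thus has a preferred lift to $\HH$, which commutes with $\Delta$ and fixes the ideal boundary. In particular the lifts of any arc $x$ are canonically labeled by the edges of $\cT$. We write $x(e)$ for the lift which has the same ideal endpoints as the geodesic dual to $e$. The complementary \emph{tiles} of $x$ are labeled by the vertices of $\cT$.

A \emph{path} is a reduced edge path $\gamma=(e_0,\dots,e_n)$ in $\cT$ with $n\geq1$. Each of its edges is traversed either \emph{forward} or \emph{backward}. At each interior vertex, the path turns left, goes straight, or turns right. An interior edge is a \emph{corner}, unless the path turns left at both ends of it or right at both ends of it. Let $|\gamma|$ be the number of corners. Thus winding around a cusp contributes nothing to $|\gamma|$.

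\begin{definition}
Let $x,y\in\cA_F$. A path $(e_0,\dots,e_n)$ is a \emph{finger from $x$ to $y$} if $x(e_0)$ meets $y(e_n)$. We put $d_F(x,x)=0$, and for $x\neq y$
\[
d_F(x,y)=2+\max\{|\gamma|:\gamma\text{ is a finger from $x$ to $y$}\},
\]
where the maximum of the empty set is $0$.
\end{definition}

Translates and reverses of fingers are fingers, with $x$ and $y$ exchanged in the second case. There are finitely many fingers from $x$ to $y$ modulo $\Delta$. Lifts of geodesics cross exactly when the corresponding lifts of all representatives meet. So fingers do not depend on the metric, they are preserved by the $\phi_g$, and
\begin{equation}\label{eq:persist}
\text{a finger at level $F$ is a finger at every level $F'\supset F$.}
\end{equation}
Here we consider two arcs of level $F'$ and their images at level $F$.

\begin{lemma}[Cutting fingers]\label{lem:cut}
Let $(e_0,\dots,e_n)$ be a finger from $x$ to $z$.
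\begin{enumerate}
\item Each subpath is a finger from $x$ to $z$.
\item For every arc $y$ there is $0\leq j<n$ such that $(e_0,\dots,e_j)$ is a finger from $x$ to $y$ or a single edge, and $(e_{j+1},\dots,e_n)$ is a finger from $y$ to $z$ or a single edge.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<j<n$, the line $y(e_j)$ separates an ideal endpoint of $x(e_0)$ from an ideal endpoint of $z(e_n)$. Hence it meets the connected set $x(e_0)\cup z(e_n)$. For (2), take the largest $j<n$ for which it meets $x(e_0)$, or $j=0$ if there is none. For (1), take $y=z$ and $y=x$ in turn, and use that distinct lifts of an arc are disjoint.
\end{proof}

By (2), $d_F$ is a metric. The $\phi_g$ are isometries, and forgetting marked points is $1$-Lipschitz.

\subsection{Forcing and hyperbolicity}
Two paths \emph{cross} if they have exactly one vertex or one edge in common, and the four edges by which they leave it alternate in the planar cyclic order. The crossing divides each path into two \emph{halves}.

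\begin{lemma}[Crossing]\label{lem:cross}
If $|\gamma|,|\gamma'|\geq6$, then some translate of $\gamma'$ crosses $\gamma$.
\end{lemma}
\begin{proof}
When a path goes straight, it passes between two incoming edges or between two outgoing edges, and these two cases alternate along the path. If both paths go straight at least twice, we can superpose passages of different kinds. They cross.

Otherwise one path, say $\gamma$, has a subpath which never goes straight and has two corners. After reversing $\gamma$ if necessary, this subpath runs forward. It has one corner with turns (left, right) and one with turns (right, left). Choose a corner of $\gamma'$, reverse $\gamma'$ if necessary so that this edge is traversed forward, and let $(s,t)$ be its turns. If $s$ is not left and $t$ is not right, translate it to the first corner of $\gamma$. Then $\gamma$ enters the common edge on the left of $\gamma'$ and leaves on its right, so the paths cross. In the other case the definition of a corner implies that $s$ is not right and $t$ is not left, and we use the second corner of $\gamma$.
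\end{proof}

\begin{lemma}[Forcing in the tree]\label{lem:forcing}
Let $\gamma$ be a finger from $x$ to $y$ and $\gamma'$ a finger from $z$ to $w$, each with at least $20$ corners. Choose a point on each. After translating $\gamma'$, the two paths cross within $12$ corners of the chosen points, and one of the four paths which join an end of $\gamma$ to an end of $\gamma'$ is a finger between the corresponding two arcs.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cross} to subpaths with six corners which lie near the chosen points and avoid the first two and last two corners. Let $e,f$ be the first and last edges of $\gamma$, and $e',f'$ those of $\gamma'$. Each half has at least two edges beyond the crossing. So we can choose distinct ideal endpoints of $x(e),z(e'),y(f),w(f')$, in this cyclic order or its reverse. The connected sets $x(e)\cup y(f)$ and $z(e')\cup w(f')$ must then meet.
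\end{proof}

\begin{proposition}[Uniform hyperbolicity]\label{prop:hyperbolic}
For all $x,y,z,w\in\cA_F$, and with $d=d_F$,
\[
d(x,y)+d(z,w)\leq\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+O(1).
\]
\end{proposition}
\begin{proof}
Let $a=d(x,y)$ and $b=d(z,w)$. If one of them is less than $22$, use the triangle inequality. Otherwise take longest fingers from $x$ to $y$ and from $z$ to $w$. Define $s,t$ by
\[
2(s+t)=a+b+d(x,z)-d(y,w),\qquad 2(s-t)=a-b+d(x,w)-d(y,z).
\]
The triangle inequality gives $s\in[0,a]$ and $t\in[0,b]$. Apply Lemma~\ref{lem:forcing} near the $s$-th corner of the first finger and the $t$-th corner of the second. Up to an error $O(1)$, one of the inequalities
\begin{align*}
d(x,z)&\geq s+t, & d(y,w)&\geq a+b-s-t,\\
d(x,w)&\geq s+b-t, & d(y,z)&\geq a-s+t
\end{align*}
holds. Each of the first two says that $d(x,z)+d(y,w)\geq a+b$, and each of the last two that $d(x,w)+d(y,z)\geq a+b$.
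\end{proof}

By \cite[Theorem~4.1]{BS}, $\cA_F$ embeds isometrically into a geodesic hyperbolic space $X_F$, with a hyperbolicity constant independent of $F$. We will use two standard facts about such spaces.
\begin{itemize}
\item A concatenation of sufficiently long geodesic segments, with bounded Gromov products at the junctions, is a quasigeodesic of controlled quality \cite[Lemma~3.1]{HLR}.
\item Two bi-infinite quasigeodesics at finite Hausdorff distance are at a distance bounded in terms of their quality. This follows from the Morse lemma \cite[III.H.1.7]{BH}.
\end{itemize}

\subsection{The square grid}
Consider the square grid in $\RR^2$ with vertex set $\frac12\ZZ^2$, and the group generated by the quarter turns about its vertices. This group contains the translations by $\ZZ^2$. The quotient is a sphere with cone points of orders $4,4,2$. We identify it with $\An$ together with its two ends, so that $o$ has order two and the grid covers an arc. Then $\HH$ covers the complement of the vertices, and ideal squares map to squares.

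As before, every arc $x$ determines a copy of the grid. It has the same vertices, and an edge $x(\epsilon)$ for each edge $\epsilon$ of the standard grid.

\begin{definition}
The \emph{displacement set} $\cD_F(x,y)\subset\RR^2$ consists of $0$ and of the vectors from the midpoint of $\epsilon$ to the midpoint of $\epsilon'$, for all pairs of edges such that $x(\epsilon)$ and $y(\epsilon')$ cross in their interiors.
\end{definition}

\begin{lemma}\label{lem:grid}
The displacement sets have the following properties.
\begin{enumerate}
\item $\cD_F(x,y)$ is invariant under quarter turns, and its vectors have norm at most $d_F(x,y)$.
\item Each vector of $\cD_F(x,z)$ is within $d_F(y,z)+1$ of $\cD_F(x,y)$.
\item There is $\sigma>0$ such that, for all $x\in\cA_{F_0}$ and $n\geq1$, the set $\cD_{F_0}(x,M^nx)$ contains a vector of norm at least $\sigma n-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
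A non-zero vector comes from a finger. Cut a path $\gamma$ at its corners into $|\gamma|+1$ stretches. The first and last edges of a stretch project to edges which share a vertex or a square, so their midpoints are at most $\frac12$ apart. This gives (1), and (2) follows from Lemma~\ref{lem:cut}.

For (3), consider the torus $\RR^2/\ZZ^2$, marked at the preimages of the marked points of $S_{F_0}$. The pseudo-Anosov representative of $M$ lifts to it. The lifted foliations have at least four prongs above the ends, so the lift is pseudo-Anosov relative to the marked points. By \cite{MM} it has positive stable translation length, say $2\sigma$, on the curve graph of the marked torus. The horizontal line through $0$ in the grid of $x$ projects to an essential simple closed curve $c$. The corresponding curve $c'$ for $M^nx$ is at distance at least $2\sigma n$ from $c$.

Suppose that a lift of $c'$ meets $m$ lifts of $c$. By \cite[Lemma~7.1]{HLR}, the two curves are joined by at most $m+1$ steps between disjoint essential curves, and these curves can be pushed off the marked points. So $m\geq2\sigma n-1$, and some crossing has vertical displacement at least $\sigma n-1$ in absolute value.
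\end{proof}

Let $\tau_F$ be the stable translation length of $M$ on $\cA_F$, and put $\tau=\tau_{F_0}$. The lemma shows that $\tau>0$. For $F\supset F_0$ and $x\in\cA_F$ we get
\begin{equation}\label{eq:tau}
|n|\,\tau\leq|n|\,\tau_F\leq d_F(x,M^nx)\leq|n|\,d_F(x,Mx).
\end{equation}

\section{Axes and orders}\label{sec:axes}
In this section we show that monotone arcs lie on the axis of $M$. We then construct the order when the speed of $M$ is unbounded.

\subsection{Monotone arcs lie on the axis}

\begin{lemma}[Chains]\label{lem:chain}
Let $x\in\cA_F$ be monotone. There are $r\geq 1$ and arcs $(x_j)_{j\in\ZZ}$ with $x_0=x$, $x_{j+r}=Mx_j$ and $d_F(x_j,x_{j+1})\leq2$, such that the following holds. If $nr\leq i\leq j\leq (n+m)r$, then every finger from $x_i$ to $x_j$ has at most $2m$ backward edges.
\end{lemma}
\begin{proof}
Let $a$ be a lift of $x$, and let $b=T^{-2}Ma$, so that $b\leq a$. Put $a_j=b\vee T^{-j}a$. Then $a_0=a$, and $a_r=b$ for large $r$. Since $T^{-1}b\leq b$ and $T^{-1}a\leq a$, we have
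\[
T^{-1}a_j\leq a_{j+1}\leq a_j.
\]
So $a_0,\dots,a_r$ project to arcs $x=x_0,\dots,x_r=Mx$, and consecutive ones are disjoint or equal. We extend the sequence periodically under $M$. As $M$ fixes the lifts of $o$, exactly two of them lie between $b$ and $a$. Hence, for all but at most two indices $0\leq j<r$, no lift of $o$ lies between $a_{j+1}$ and $a_j$.

Let $\zeta\in\HH$ be a point which lies on no lift of these arcs, and let $v_j$ be the vertex of $\cT$ labeling the tile of $x_j$ which contains $\zeta$. If $x_j\neq x_{j+1}$, these two arcs cut $\An$ into two discs. The lifts of the disc which does not contain $o$ are the regions between $x_j(e)$ and $x_{j+1}(e)$. So either $v_{j+1}=v_j$, or $\zeta$ lies in such a region and $v_j,v_{j+1}$ are the endpoints of $e$. If no lift of $o$ lies between $a_{j+1}$ and $a_j$, this region is to the left of $x_j(e)$ and to the right of $x_{j+1}(e)$, and the step from $v_j$ to $v_{j+1}$ is forward. Thus $(v_j)$ is a walk in $\cT$ with at most two backward steps per period.

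Now let $(e_0,\dots,e_k)$ be a finger from $x_i$ to $x_j$. Near a crossing of $x_i(e_0)$ with $x_j(e_k)$ we can choose $\zeta$ so that, in the direction of the path, $v_i$ lies before $e_0$ and $v_j$ lies beyond $e_k$. The walk from $v_i$ to $v_j$ must traverse every edge of the finger in that direction.
\end{proof}

\begin{lemma}[No backtracking]\label{lem:additive}
Suppose that all fingers from $x$ to $y$, and all fingers from $y$ to $z$, have at most two backward edges. Then
\[
d_F(x,z)\geq d_F(x,y)+d_F(y,z)-O(1).
\]
\end{lemma}
\begin{proof}
By the triangle inequality we may assume that both distances on the right exceed $100$. Take longest fingers $\gamma$ from $x$ to $y$ and $\gamma'$ from $y$ to $z$. Apply Lemma~\ref{lem:forcing} at $30$ corners before the end of $\gamma$ and $30$ corners after the start of $\gamma'$. There is no finger from $y$ to $y$. A finger from the start of $\gamma$ to the start of $\gamma'$ would run through more than ten edges of $\gamma'$ in reverse. It would be a finger from $x$ to $y$ with more than two backward edges. In the same way there is no finger from the end of $\gamma$ to the end of $\gamma'$. So the path from the start of $\gamma$ to the end of $\gamma'$ is a finger from $x$ to $z$.
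\end{proof}

\begin{proposition}\label{prop:axis}
There are universal constants $L,K$ with the following property. Let $x,y\in\cA_F$ be monotone, with $d_F(x,Mx)\geq L$ and $d_F(y,My)\geq L$. Then $d_F(x,Mx)\leq K\tau_F$, and $y$ is within distance $K$ of some arc in the chain of $x$.
\end{proposition}
\begin{proof}
Join consecutive points $M^nx$ by geodesics in $X_F$. By Lemmas~\ref{lem:chain} and~\ref{lem:additive} the Gromov products at the junctions are $O(1)$. For $L$ large, we get a quasigeodesic of universal quality, which proves the first claim. The same holds for $y$. The two quasigeodesics are at finite Hausdorff distance, so $y$ is within $O(1)$ of some segment $[M^nx,M^{n+1}x]$. By Lemma~\ref{lem:additive} again, the arcs $x_j$ with $nr\leq j\leq(n+1)r$ are within $O(1)$ of this segment. They go from one endpoint to the other in steps of size at most $2$, so one of them is within $O(1)$ of $y$.
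\end{proof}

\subsection{Passing to the limit}
Exhaust $H$ by levels $F_0\subset F_1\subset\cdots$, and choose a monotone arc $\ell_i$ of level $F_i$. For $g\in\hH$ put $g_i=\phi_g\ell_i$. Given any level $F$, the arc $g_i$ defines a monotone arc of level $F$ for all large $i$. Note that $(gT)_i=Mg_i$.

\begin{lemma}\label{lem:normalize}
After replacing each $\ell_i$ by its image under a power of $M$, the sequence $(g_i)$ is bounded in $\cA_F$ for every $g$ and $F$.
\end{lemma}
\begin{proof}
Let $F\supset F_0$. By Proposition~\ref{prop:axis}, $d_F(x,Mx)$ is bounded as $x$ ranges over the monotone arcs of level $F$. By \eqref{eq:tau} their orbits are quasigeodesics of bounded quality. So there is $C_F$ such that any two monotone arcs $x,y$ satisfy $d_F(y,M^kx)\leq C_F$ for some $k$.

Using this at level $F_0$, we normalize the $\ell_i$ to form a bounded subset of $\cA_{F_0}$. If $d_F(\ell_j,M^k\ell_i)\leq C_F$, then the same inequality holds at level $F_0$, and \eqref{eq:tau} bounds $|k|$. So $(\ell_i)$ is bounded at every level. The claim for $(g_i)$ follows because $\phi_g$ is an isometry.
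\end{proof}

Fix a non-principal ultrafilter on the indices $i$; the words \emph{almost every $i$} refer to it. For $g,h\in\hH$, let $d_F(g,h)$ be the value taken by $d_F(g_i,h_i)$ for almost every $i$. It is non-decreasing in $F$, and $d_{kFk^{-1}}(kg,kh)=d_F(g,h)$. Therefore
\[
d(g,h)=\sup_Fd_F(g,h)\in[0,\infty]
\]
is left-invariant and satisfies the triangle inequality. We distinguish two cases, according to whether the speed $d(1,T)$ is infinite or finite.

\subsection{Unbounded speed}

\begin{proposition}\label{prop:unbounded}
If $d(1,T)=\infty$, then $\hH$ has a left-invariant total preorder with $1<T$.
\end{proposition}
\begin{proof}
For $x,y\in\cA_F$, let $p_F(x,y)$ be the largest number of corners of a finger from $x$ to $y$ whose edges are all forward. Then $p_F\leq d_F$, and Lemma~\ref{lem:cut} gives
\begin{equation}\label{eq:p}
p_F(x,z)\leq p_F(x,y)+p_F(y,z)+2.
\end{equation}
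Define $p_F(g,h)$ by passing to the limit as above. It is non-decreasing in $F$, by \eqref{eq:persist}. Write $g\prec h$ if $\sup_Fp_F(g,h)=\infty$. This relation is left-invariant, and by \eqref{eq:p}, $g\prec k$ implies $g\prec h$ or $h\prec k$. A finger from $\ell_i$ to $M\ell_i$ has at most two backward edges, so it splits into at most three forward subpaths. Hence $1\prec T$. It remains to show that $g\prec h$ and $h\prec g$ cannot both hold. The negation of $h\prec g$ will then be the required preorder $g\leq h$.

Fix $g,h$. Since $d(g,gT)=d(h,hT)=\infty$, Proposition~\ref{prop:axis} applies to $x=g_i$ and $y=h_i$, for every large enough level $F\supset F_0$ and almost every $i$. It gives an integer $n$, and an arc $z$ in the chain of $x$ between $M^nx$ and $M^{n+1}x$, such that $d_F(y,z)\leq K$.

We bound $n$ by looking at level $F_0$. By \eqref{eq:persist}, Lemma~\ref{lem:additive} applies there to $M^nx,z,M^{n+1}x$. So $d_{F_0}(M^nx,z)\leq d_{F_0}(x,Mx)+O(1)$, and
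\[
|n|\,\tau\leq d_{F_0}(x,M^nx)\leq d_{F_0}(g,h)+d_{F_0}(g,gT)+O(1).
\]
This bound does not depend on $F$.

Suppose $n\geq0$. Reversing a forward finger from $z$ to $x$ gives a finger from $x$ to $z$ whose edges are all backward. By Lemma~\ref{lem:chain}, $p_F(z,x)\leq2(n+1)$, so $p_F(y,x)\leq K+2n+4$. If $n<0$, we get $p_F(x,y)\leq K+2|n|+2$ in the same way. Thus $\min\{p_F(g,h),p_F(h,g)\}$ is bounded independently of $F$. Both quantities are non-decreasing in $F$, so one of them is bounded.
\end{proof}

\section{Bounded speed and rotation sets}\label{sec:bounded}
In this section we assume $d(1,T)<\infty$. We construct the order from the displacement sets of large powers of $M$, which play the role of the rotation set.

\subsection{Finiteness}
The next statement replaces the metric WPD property of \cite{HLR} in our setting.

\begin{lemma}\label{lem:finite}
We have $d(g,h)<\infty$ for all $g,h\in\hH$.
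\end{lemma}
\begin{proof}
Let $F\supset F_0$, $x=g_i$ and $y=h_i$. For almost every $i$, both arcs are moved at most $d(1,T)$ by $M$. By \eqref{eq:tau} their orbits are quasigeodesics whose quality does not depend on $F$. So $d_F(y,M^kx)\leq C$ for some $k$, with $C$ independent of $F$. At level $F_0$ this gives $|k|\,\tau\leq C+d_{F_0}(g,h)$. Finally $d_F(x,y)\leq C+|k|\,d(1,T)$.
\end{proof}

\subsection{Combs}
For $p=(p_1,p_2)\in\ZZ^2$, consider the parts of the standard grid which lie in the half-strips
\[
(-\infty,p_1]\times[p_2,p_2+1)\qquad\text{and}\qquad[p_1,\infty)\times[p_2,p_2+1).
\]
Each is a path-connected union of vertices and open edges. Their copies in the grid of an arc $x$ are the \emph{combs} $x^-(p)$ and $x^+(p)$. Put
\[
\cR_F(x,y)=\{u\in\ZZ^2:\ x^-(0)\cap y^+(u)\neq\emptyset\}.
\]
Two combs meet if and only if they share a vertex or contain edges which cross. So $\cR_F(x,y)$ increases with the level and is preserved by the $\phi_g$. It is stable under adding $(-1,0)$, and it is at Hausdorff distance at most $4$ from $\cD_F(x,y)+(-\infty,0]\times\{0\}$.

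For $g,h\in\hH$, let $\cR(g,h)$ be the set of $u$ such that, for some $F$, we have $u\in\cR_F(g_i,h_i)$ for almost every $i$. Then $\cR(kg,kh)=\cR(g,h)$.

\begin{lemma}[Forcing in the plane]\label{lem:plane}
Let $u\in\cR(g,h)$ and $u'\in\cR(g',h')$. Let $w\in\ZZ^2$ satisfy
\[
w_2>2d(g,g')\qquad\text{and}\qquad u_2'-u_2-w_2>2d(h,h').
\]
Then $u'-w\in\cR(g,h')$ or $u+w\in\cR(g',h)$.
\end{lemma}
\begin{proof}
Choose a level at which both assumptions on $u,u'$ are witnessed. Write $x,y,x',y'$ for $g_i,h_i,g'_i,h'_i$. For almost every $i$ the sets
\[
x^-(0)\cup y^+(u)\qquad\text{and}\qquad x'^-(-w)\cup y'^+(u'-w)
\]
are path-connected. Each contains a proper line whose two tails lie on horizontal grid lines. Recall that distinct arcs are at distance at least $2$. By Lemma~\ref{lem:grid}(1) and the conditions on $w$, the two left combs are disjoint, and so are the horizontal lines which carry the left tails. The same holds on the right. The first line is above the second on the left, and below it on the right, so the two lines meet. Hence $x^-(0)$ meets $y'^+(u'-w)$, or $x'^-(-w)$ meets $y^+(u)$. One of the two possibilities holds for almost every $i$.
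\end{proof}

For $n\geq1$ and $k\in\ZZ$, put
\[
f_n(k)=\sup\{j\in\ZZ:\ (j,k)\in\cR(1,T^n)\}\in\ZZ\cup\{-\infty\}.
\]

\begin{lemma}[Shape of the boundary]\label{lem:shape}
There are $c,C>0$ such that, for all large $n$ and all $|k|\leq cn$,
\[
cn\leq f_n(k)\leq Cn,\qquad|f_n(k+1)-f_n(k)|\leq C,\qquad f_{n+1}(k)\leq f_n(k)+C.
\]
\end{lemma}
\begin{proof}
Write $f=f_n$. Lemma~\ref{lem:grid}(1) gives $f\leq n\,d(1,T)+4$. Let $k<l<m$ with $f(k)$ and $f(m)$ finite. Apply Lemma~\ref{lem:plane} with $g=g'=1$, $h=h'=T^n$ and $w=(j,l-k)$. For every $j\in\ZZ$ we get
\[
f(k+m-l)\geq f(m)-j\qquad\text{or}\qquad f(l)\geq f(k)+j.
\]
Taking $j$ very negative shows that $f(l)$ is finite. Taking $j=f(l)-f(k)+1$ gives
\begin{equation}\label{eq:concave}
f(l)+f(k+m-l)\geq f(k)+f(m)-1.
\end{equation}

We deduce that $f$ is within $1$ of its concave envelope. Subtract from $f$ the affine function which agrees with it at $k$ and $m$. This does not affect \eqref{eq:concave}. Suppose that the difference has a negative minimum $-\mu$ on $[k,m]$, attained at $l$, with say $l-k\leq m-l$. Then \eqref{eq:concave} for $k<l<2l-k$ gives $-2\mu\geq-\mu-1$, so $\mu\leq1$.

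By Lemma~\ref{lem:grid}(1) and (3), $\cR(1,T^n)$ has points within distance $4$ of the four quarter turns of a vector of norm at least $\sigma n-1$. For small $c>0$ and large $n$, its convex hull thus contains $[-3cn,3cn]^2$. The concave envelope of $f$ is therefore at least $3cn$ on $[-3cn,3cn]$. It is also bounded above by a constant times $n$, so its slopes on $[-2cn,2cn]$ are bounded independently of $n$. This proves the first two estimates. By Lemma~\ref{lem:grid}(2), each point of $\cR(1,T^{n+1})$ is within $d(1,T)+9$ of $\cR(1,T^n)$. Together with the bound on the slopes, this proves the third.
\end{proof}

\subsection{The order at a boundary point}

\begin{proposition}\label{prop:bounded}
If $d(1,T)<\infty$, then $\hH$ has a left-invariant total preorder with $1<T$.
\end{proposition}
\begin{proof}
We construct a relation $Q\subset\hH\times\hH$ with three properties:
\begin{enumerate}
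\item[(a)] whether $(g,h)\in Q$ depends only on $g^{-1}h$;
\item[(b)] $(1,T)\in Q$ and $(1,1)\notin Q$;
\item[(c)] if $(g,h),(g',h')\in Q$, then $(g,h')\in Q$ or $(g',h)\in Q$.
\end{enumerate}
This suffices. Indeed, by (c) the sets $I(h)=\{g:(g,h)\in Q\}$ are totally ordered by inclusion. Put $h\leq h'$ if $I(h)\subset I(h')$. This preorder is left-invariant by (a), and $1<T$ by (b).

By compactness it is enough to construct $Q$ on an arbitrary finite set $\Omega\subset\hH$ containing $1$ and $T$. Let $\delta$ be twice its diameter for $d$, which is finite by Lemma~\ref{lem:finite}.

\smallskip\noindent\emph{Step 1: many boundary points move.}
Let $m$ be large, and put $m'=\lceil 2C/c\rceil m$. For $|k|\leq cm$, Lemma~\ref{lem:shape} gives $f_{m'}(k)-f_m(k)\geq cm'/2$. Each step $n\mapsto n+1$ contributes at most $C$. So $f_{n+1}(k)>f_n(k)$ for a proportion at least $c/2C$ of the $n\in[m,m')$. By averaging, we can fix $n\in[m,m')$ for which this holds for a proportion at least $c/2C$ of the integers $|k|\leq cm$. For each such $k$, the point $v=(f_n(k)+1,k)$ lies in $\cR(1,T^{n+1})$ and not in $\cR(1,T^n)$. We color it by the relation
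\[
Q_v=\{(g,h)\in\Omega\times\Omega:\ v\in\cR(g,hT^n)\}.
\]
All these relations satisfy (a) and (b).

\smallskip\noindent\emph{Step 2: a parallelogram of one color.}
The number of colors depends only on $\Omega$. So we can select at least $\varepsilon m$ of our points which have the same color $Q$, and whose heights differ pairwise by more than $\delta$. Here $\varepsilon>0$ does not depend on $m$. List them by height. At least half of the gaps between consecutive heights are bounded independently of $m$. By the second estimate of Lemma~\ref{lem:shape}, the corresponding difference vectors lie in a finite set which does not depend on $m$. For $m$ large, two of these vectors are equal. We obtain points
\[
v,\quad v+w,\quad v',\quad v'+w
\]
of color $Q$, with $w_2>\delta$ and $v_2'-v_2>\delta$.

\smallskip\noindent\emph{Step 3: forcing.}
Let $(g,h),(g',h')\in Q$. Then $v\in\cR(g,hT^n)$ and $v'+w\in\cR(g',h'T^n)$. Since $T$ is central, $d(hT^n,h'T^n)=d(h,h')$. So Lemma~\ref{lem:plane} applies with $u=v$ and $u'=v'+w$. It gives $v'\in\cR(g,h'T^n)$ or $v+w\in\cR(g',hT^n)$. Both $v'$ and $v+w$ have color $Q$, which proves (c).
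\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alternative}]
If $M$ is pseudo-Anosov on no level, Proposition~\ref{prop:discs} gives case (2). Otherwise Propositions~\ref{prop:unbounded} and~\ref{prop:bounded} give case (1).
\end{proof}

\section{Examples and a question}\label{sec:examples}

\subsection{Triangle groups}
Let $H\subset\mathrm{SL}_2(\RR)$ be the preimage of a cocompact triangle group. No non-trivial element has the eigenvalue $1$, so $H$ acts freely on $\RR^2\setminus\{0\}$. It is generated by elements of finite order, and $T$ has finite order in the abelianization of $\hH$ because the Euler number is not zero. So case (2) of Theorem~\ref{thm:alternative} fails, and some braid of $H$ is pseudo-Anosov. An order as in case (1) is provided by the action on the universal cover of the circle of directions. This example shows that pseudo-Anosov braids do occur for free actions. It also shows that Theorem~\ref{thm:germs} fails for groups which are only generated by elements of finite order, even if they act freely.

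\subsection{Exotic abelian groups}
The groups of Theorem~\ref{thm:torus} need not be conjugate to groups of translations. Blow up one orbit of the action of $\mathbb{Q}/\ZZ$ on the circle, as in Denjoy's construction. Every element still has finite order, but the action is no longer equicontinuous. Its product with the trivial action on a second circle is an example.

\subsection{The sphere}
On the sphere every periodic orientation-preserving homeomorphism has fixed points. If the group has no finite orbit, there is no distinguished loop along which to move a point, and we have no substitute for the central braid $M$. Theorem~\ref{thm:germs} says that all point stabilizers are locally cyclic, but the following remains open.

\begin{question}
Does every finitely generated periodic group of homeomorphisms of the sphere have a finite orbit?
\end{question}

\begin{thebibliography}{BHMMW22}

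\bibitem[BS00]{BS} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem[BHMMW22]{BHMMW} J.~Bowden, S.~Hensel, K.~Mann, E.~Militon and R.~Webb, \emph{Rotation sets and actions on curves}, Adv. Math. 408 (2022).

\bibitem[BHW22]{BHW} J.~Bowden, S.~Hensel and R.~Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. 35 (2022).

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cal04]{Cal} D.~Calegari, \emph{Circular groups, planar groups, and the Euler class}, Geom. Topol. Monogr. 7 (2004).

\bibitem[Con18]{Con} J.~Conejeros, \emph{On periodic groups of homeomorphisms of the $2$-dimensional sphere}, Algebr. Geom. Topol. 18 (2018).

\bibitem[CK94]{CK} A.~Constantin and B.~Kolev, \emph{The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere}, Enseign. Math. 40 (1994).

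\bibitem[FM12]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fis11]{Fisher} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011.

\bibitem[Fri79]{Fried} D.~Fried, \emph{Fibrations over $S^1$ with pseudo-Anosov monodromy}, in Travaux de Thurston sur les surfaces, Expos\'e 14, Ast\'erisque 66--67 (1979).

\bibitem[GG04]{GG} J.-M.~Gambaudo and \'E.~Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[GL14]{GL1} N.~Guelman and I.~Liousse, \emph{Burnside problem for measure preserving groups and for $2$-groups of toral homeomorphisms}, Geom. Dedicata 168 (2014).

\bibitem[GL17]{GL2} N.~Guelman and I.~Liousse, \emph{Burnside problem for groups of homeomorphisms of compact surfaces}, Bull. Braz. Math. Soc. 48 (2017).

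\bibitem[HLR25]{HLR} S.~Hensel and F.~Le Roux, \emph{Rotation sets and axes in the fine curve graph for torus homeomorphisms}, arXiv:2509.26156.

\bibitem[HKR20]{HKR} S.~Hurtado, A.~Kocsard and F.~Rodr\'iguez Hertz, \emph{The Burnside problem for $\mathrm{Diff}_\omega(S^2)$}, Duke Math. J. 169 (2020).

\bibitem[Lan23]{Landry} M.~Landry, \emph{Stable loops and almost transverse surfaces}, Groups Geom. Dyn. 17 (2023).

\bibitem[LCT18]{LCT} P.~Le Calvez and F.~Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. 212 (2018).

\bibitem[MM99]{MM} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[Seo26]{Seo} D.~Seo, \emph{A note on the Burnside problem for homeomorphism groups of manifolds}, arXiv:2604.15627.

\bibitem[Shu72]{Shu} V.~P.~Shunkov, \emph{On periodic groups with an almost regular involution}, Algebra and Logic 11 (1972).

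\bibitem[Sta62]{Sta} J.~Stallings, \emph{On fibering certain $3$-manifolds}, in Topology of $3$-manifolds and related topics, Prentice-Hall, 1962.

\bibitem[Thu86]{Thu} W.~Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no.~339.

\end{thebibliography}

\end{document}
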